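\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\hdim}{\dim_{\mathrm H}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cf}{\mathcal F}
\newcommand{\cg}{\mathcal G}
\newcommand{\cp}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title[A Jarn\'ik--Besicovitch theorem for carpets]{A Jarn\'ik--Besicovitch theorem for Bedford--McMullen carpets}
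\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hausdorff dimension of the $\tau$-approximable points of a self-similar set is known when $\tau$ is close to the Dirichlet exponent. It obeys the rule predicted by Bugeaud and Durand: codimensions add. He and Liao asked for which fractals this rule is valid.

We determine the dimension near the Dirichlet exponent, for simultaneous and for dual approximation, on every Bedford--McMullen carpet with at least two non-empty columns and at least two rectangles in some column. Codimensions add exactly when the fibres are uniform. Otherwise the dimension is given by two parameters of a pressure function, and it drops quadratically instead of linearly. In particular, the very well approximable points have full Hausdorff dimension in all these carpets.
\end{abstract}
\maketitle

\section{Introduction}

Let $|\cdot|$ be the supremum norm. For $\tau>0$, put
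\begin{align*}
W(\tau)&:=\{x\in\R^2:|qx-p|<q^{-\tau}\text{ for i.m. }(p,q)\in\Z^2\times\N\},\\
W^*(\tau)&:=\{x\in\R^2:|q\cdot x-p|<|q|^{-\tau}\text{ for i.m. }(p,q)\in\Z\times(\Z^2\setminus\{0\})\},
\end{align*}
where i.m. means \emph{infinitely many}. By Dirichlet's theorem, $W(1/2)=W^*(2)=\R^2$. A point lying in $W(\tau)$ for some $\tau>1/2$ is called \emph{very well approximable}. The planar forms of the Jarn\'ik--Besicovitch theorem \cite{Jarnik,BoveyDodson} are
\[
\hdim W(\tau)=\frac3{1+\tau}\quad(\tau\ge 1/2),\qquad \hdim W^*(\tau)=1+\frac3{1+\tau}\quad(\tau\ge2).
\]

Mahler \cite{Mahler} asked how well the points of the middle-third Cantor set can be approximated by rationals, and Kleinbock, Lindenstrauss and Weiss \cite{KLW} took up the problem for general fractals. For self-similar measures, the analogue of Khintchine's theorem was proved by B\'enard, He and Zhang \cite{BHZ1,BHZ2}, after work of Khalil and Luethi \cite{KL}. Concerning dimension, Levesley, Salp and Velani \cite{LSV} conjectured that very well approximable numbers have full dimension in the Cantor set. Bugeaud and Durand \cite{BD} proposed an exact formula, which near the Dirichlet exponent says that codimensions add. For a planar set $K$ this rule reads
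\begin{equation}\label{eq:add}
\hdim(K\cap W(\tau))=\hdim K-\kappa,\qquad\text{where }\kappa:=2-\hdim W(\tau).
\end{equation}
Chen \cite{Chen} proved the first conjecture. Following partial results in \cite{Yu,Chen,HL1}, He and Liao established the rule near the Dirichlet exponent for self-similar sets in every dimension. We quote the planar case.

\begin{thm}[{\cite[Theorem 1.1]{HL2}}]\label{t:HL}
Let $K\subset\R^2$ be the attractor of a finite strongly irreducible system of similarities with the open set condition. Then \eqref{eq:add} holds for all $\tau>1/2$ sufficiently close to $1/2$.
\end{thm}

In \cite[Section 1]{HL2} they ask under what conditions on a fractal set the formula \eqref{eq:add} holds. We study this question for the basic family of non-conformal fractals. Fix integers $n>m\ge2$ and a non-empty set of digits $D\subset\{0,\dots,m-1\}\times\{0,\dots,n-1\}$. The associated \emph{Bedford--McMullen carpet} is
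\[
K:=\pi(D^\N),\qquad \pi(\omega):=\sum_{j\ge1}\diag(m,n)^{-j}\omega_j.
\]
Let $I$ be the set of non-empty columns of $D$, and let $N_i$ be the number of digits in column $i\in I$. The carpet has \emph{uniform fibres} if all $N_i$ are equal. Set
\[
\theta:=\frac{\log m}{\log n},\qquad P(\beta):=\log_m\sum_{i\in I}N_i^\beta,\qquad S(\beta):=P(\beta)+(\theta-\beta)P'(\beta).
\]
Bedford \cite{Bedford} and McMullen \cite{McMullen} proved that $\hdim K=P(\theta)=S(\theta)$, and that this equals the box dimension only when the fibres are uniform. We call $K$ \emph{non-degenerate} if $\#I\ge2$ and $\max_iN_i\ge2$. This is automatic if the fibres are not uniform, and also if $\hdim K>1$. Badly approximable points in carpets are studied in \cite{DFSU}. For well approximable points in a general carpet, even the analogue of the Levesley--Salp--Velani conjecture appears to have been open.

Suppose that the fibres are not uniform. Then $P''>0$ and $S'(\beta)=(\theta-\beta)P''(\beta)$. So for each small $\kappa>0$ there is a unique pair $0<\beta_-<\theta<\beta_+<1$ such that
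\begin{equation}\label{eq:beta}
S(\beta_-)=S(\beta_+)\quad\text{and}\quad\theta(1-\theta)\big(P'(\beta_+)-P'(\beta_-)\big)=\kappa.
\end{equation}
Define
\[
s(\kappa):=\begin{cases}\hdim K-\kappa&\text{if the fibres are uniform},\\ S(\beta_-)=S(\beta_+)&\text{otherwise}.\end{cases}
\]
This function is strictly decreasing and tends to $\hdim K$ as $\kappa\to0$.

\begin{thm}\label{t:main}
Let $K$ be a non-degenerate Bedford--McMullen carpet. There exists $\kappa_0>0$ such that
\begin{enumerate}[\upshape(1)]
\item $\hdim(K\cap W(\tau))=s(\kappa)$ whenever $\kappa:=2-\frac3{1+\tau}$ lies in $(0,\kappa_0)$;
\item $\hdim(K\cap W^*(\tau))=s(\kappa)$ whenever $\kappa:=1-\frac3{1+\tau}$ lies in $(0,\kappa_0)$.
\end{enumerate}
The same formulae hold for the points of exact exponent $\tau$, that is, after removing $\bigcup_{\tau'>\tau}W(\tau')$ in {\upshape(1)} and $\bigcup_{\tau'>\tau}W^*(\tau')$ in {\upshape(2)}.
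\end{thm}

In the non-uniform case, Taylor expansion of \eqref{eq:beta} at $\theta$ gives
\[
\beta_\pm=\theta\pm\frac{\kappa}{2\theta(1-\theta)P''(\theta)}+O(\kappa^2).
\]
We obtain the following consequences.

\begin{cor}\label{c:main}
Let $K$ be a non-degenerate Bedford--McMullen carpet.
\begin{enumerate}[\upshape(1)]
\item The very well approximable points of $K$ have Hausdorff dimension $\hdim K$.
\item For $\tau>1/2$ close to $1/2$, formula \eqref{eq:add} holds if and only if $K$ has uniform fibres. If the fibres are not uniform, then
\[
\hdim(K\cap W(\tau))=\hdim K-\frac{\kappa^2}{8\theta^2(1-\theta)^2P''(\theta)}+O(\kappa^3).
\]
\end{enumerate}
\end{cor}

For example, if $m=2$, $n=3$ and $D=\{(0,0),(0,2),(1,1)\}$, then the dimension is approximately $1.3497-13.95\kappa^2$.

\begin{rem}
Here is the reason for the failure of \eqref{eq:add}. A good rational approximation at scale $m^{-k}$ costs a factor $m^{-\kappa k}$ in mass, but this cost is paid only along a sparse sequence of scales. A square of side $m^{-k}$ records $k$ horizontal digits and only $\theta k$ vertical digits. One can therefore gain entropy at this scale by favouring heavy columns up to position $\theta k$ and light columns afterwards. The two biases are $\beta_+$ and $\beta_-$. The gain is of first order in $\beta_+-\beta_-$, while the loss at the other scales is of second order.
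\end{rem}

\begin{rem}
Theorem \ref{t:HL} rests on the effective equidistribution theorem of \cite{BHZ2}. That theorem has been extended to weighted flows and products of self-similar measures \cite{AG,Zhang}, and to smooth images of self-similar measures \cite{Shao}. These results do not cover the measures needed here. A carpet with non-uniform fibres is not a product, and our digit distributions must vary with the position. We therefore prove the required estimate, Theorem \ref{t:walk}, directly. As in \cite{BH,BHZ1,BHZ2}, we show that a random walk acquires almost full dimension and then use mixing. In place of a discretized projection theorem, we use a convexity property of entropy and a resampling argument.
\end{rem}

\begin{rem}
Measuring a $\limsup$ set against a suitably chosen Gibbs measure is a technique of Barral and Seuret \cite{BS}, Daviaud \cite{Daviaud} and He \cite{He}. We use it with non-stationary measures on a non-conformal set, so we carry out the transference by hand. Digit frequencies that change at geometrically spaced positions were used on carpets by B\'ar\'any and Rams \cite{BR} and by Banaji and Kolossv\'ary \cite{BK}. Discarding branches that go too far into the cusp is an idea from \cite{HL2}.
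\end{rem}

\begin{rem}
As in Theorem \ref{t:HL}, the exponent must be close to the Dirichlet exponent, and we do not compute $\kappa_0$. We also do not treat degenerate carpets, which lie in a vertical line or have a single rectangle in each non-empty column.
\end{rem}

We write $A\ll B$ or $A=O(B)$ if $|A|\le CB$ for a constant $C$, and $A\asymp B$ if $A\ll B\ll A$. Subscripts indicate further dependence of the constant. Section \ref{s:pre} lists the known results that we use. Section \ref{s:walk} proves the estimate for random walks on the space of lattices. Section \ref{s:proof} applies it to carpets and proves Theorem \ref{t:main}.

\section{Preliminary}\label{s:pre}

We begin with the geometry of $K$. For real $k\ge0$ and $\omega\in D^\N$, the \emph{approximate square} $Q_k(\omega)$ of level $k$ is the set of $\omega'$ such that $\omega'_j=\omega_j$ for $j\le\theta k$, and $\omega_j'$ lies in the column of $\omega_j$ for $j\le k$. The squares of level $k$ partition $D^\N$. They are mapped by $\pi$ into rectangles with disjoint interiors and sides $\asymp m^{-k}$. Hence a ball of radius $m^{-k}$ meets the images of $O(1)$ of them, and the mass distribution principle gives the following standard fact.

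\begin{lem}[see \cite{McMullen,BP}]\label{l:mdp}
Let $\nu^*$ be a probability measure on $D^\N$ such that $\nu^*(Q_k(\omega))\le m^{-sk+o(k)}$ as $k\to\infty$, for $\nu^*$-almost every $\omega$. Then $\pi_*\nu^*$ vanishes on every Borel set of Hausdorff dimension less than $s$.
\end{lem}

Let $X=\mathrm{SL}_3(\R)/\mathrm{SL}_3(\Z)$ be the space of unimodular lattices in $\R^3$. It has dimension $8$. We give it the Haar probability measure $\mu_X$ and the metric induced by a right-invariant Riemannian metric on $\mathrm{SL}_3(\R)$. An element $g$ then acts with Lipschitz constant $O(\|\Ad g\|)$. For $z\in X$ with dual lattice $z^*$, put
\[
\alpha(z):=\max_{w\in z\setminus\{0\}}|w|^{-1},\qquad\alpha^*(z):=\alpha(z^*),\qquad\hgt(z):=\max\{\alpha(z),\alpha^*(z)\}.
\]
The injectivity radius at $z$ is $\gg\hgt(z)^{-2}$. Fix an integer $\lambda\ge100n^2$ and write
\[
a:=\diag(\lambda^{1/3},\lambda^{1/3},\lambda^{-2/3}),\qquad u(x):=\begin{pmatrix}I_2&x\\0&1\end{pmatrix}\quad(x\in\R^2).
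\]
Note that $au(x)a^{-1}=u(\lambda x)$.

\begin{thm}[Kleinbock and Margulis]\label{t:KM}
There exist $l_0\in\N$ and $c_0\in(0,1)$ such that the following hold, where $f:X\to\R$ is smooth and $\|f\|$ is its $C^{l_0}$ norm.
\begin{enumerate}[\upshape(1)]
\item $\mu_X(\alpha\ge R)=\mu_X(\alpha^*\ge R)\asymp R^{-3}$ for $R\ge1$.
\item If $\int f\,d\mu_X=0$, then $\int f(gz)f(z)\,d\mu_X(z)\ll\|g\|^{-c_0}\|f\|^2$ for all $g\in\mathrm{SL}_3(\R)$.
\item If $\phi\in C_c^\infty(\R^2)$, $t\ge1$ and $\hgt(z)\le\lambda^{c_0t}$, then
\[
\int\phi(x)f(a^tu(x)z)\,dx=\int\phi\,dx\int f\,d\mu_X+O_\phi(\lambda^{-c_0t}\|f\|).
\]
\end{enumerate}
\end{thm}

For (1) and (2), see \cite[Proposition 7.1 and Section 3]{KM99}. Part (3) is from \cite{KM12}; the dependence on $z$ is made explicit in \cite[Theorem 2.5]{KMi}.

We write $H(\cdot\mid\cdot)$ for conditional Shannon entropy, with logarithms to base $\lambda$. Besides the chain rule, Pinsker's inequality and the data processing inequality, we need the following continuity property.

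\begin{lem}[see \cite{AF}]\label{l:cont}
Suppose that, for each value of $B$, the variable $A$ is confined to a prescribed set of at most $N$ values. Then $H(A\mid B)$ is uniformly continuous in the law of $(A,B)$ for the total variation distance, with a modulus depending only on $N$.
\end{lem}

For each integer $\ell\ge0$, let $\cp_\ell$ be the Voronoi partition of a maximal $\lambda^{-\ell}$-separated subset of $X$. For a random lattice $Z$, put $H_\ell(Z\mid\cg):=H(\cp_\ell(Z)\mid\cg)$. Since $X$ has bounded curvature, a set of diameter $O(\lambda^{j-\ell})$ with $0\le j\le\ell$ meets $O(\lambda^{8j})$ cells of $\cp_\ell$. Thus $H_\ell$ and $H_{\ell'}$ differ by $O(1+|\ell-\ell'|)$. A cell containing a point of height at most $\lambda^{\ell/10}$ has measure $\asymp\lambda^{-8\ell}$. In particular,
\begin{equation}\label{eq:maxent}
\hgt(Z)\le\lambda^{\ell/10}\text{ almost surely}\quad\Longrightarrow\quad H_\ell(Z)\le8\ell+O(1).
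\end{equation}

\section{Cusp excursions of non-stationary random walks}\label{s:walk}

Fix $\varrho\in(0,1)$. In this section constants may depend on $n$, $\lambda$ and $\varrho$, times are integers, and $\log$ means $\log_\lambda$.

\begin{defn}\label{d:env}
An \emph{environment} is a sequence of vectors $v_{t,1},v_{t,2}\in\R^2$, $t\ge0$, of norm at most $n$, such that the first coordinate of $v_{t,2}$ is zero, and either $v_{t,i}=0$ or the $i$th coordinate of $v_{t,i}$ has absolute value at least $1/n$. The time $t$ is \emph{$i$-active} if $v_{t,i}\ne0$.

The environment is \emph{$\ve$-regular} on an interval of length $T$ if the following holds for $i=1,2$ and all $b\ge1$. In every family of at least $\ve T$ disjoint, equally spaced subintervals of length $b$, the proportion containing no $i$-active time is at most $(1-\varrho)^b+\ve$.
\end{defn}

Such an environment is $\ve'$-regular on every subinterval of length at least $\ve T/\ve'$. Let $\zeta_{t,i}$ be independent fair bits in $\{0,1\}$. We write $\zeta_{[t,t')}$ for the bits with time in $[t,t')$, and $\cf_t$ for the $\sigma$-algebra generated by $\zeta_{[0,t)}$. Given an environment and $Z_0\in X$, define $Z_{t+1}:=a\,u(\zeta_{t,1}v_{t,1}+\zeta_{t,2}v_{t,2})Z_t$. Then
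\[
Z_{t+k}=a^ku(x_{t,k})Z_t,\qquad x_{t,k}:=\sum_{j=0}^{k-1}\sum_{i=1}^2\lambda^{-j}\zeta_{t+j,i}v_{t+j,i},\qquad|x_{t,k}|\le4n.
\]

\begin{thm}\label{t:walk}
There exist $\ve_0,c,\sigma\in(0,1]$ and $C,T_0\ge1$ with the following properties. Let $0<\ve\le\ve_0$ and $T\ge T_0$, and let the environment be $\ve$-regular on $[0,T)$.
\begin{enumerate}[\upshape(1)]
\item For $0\le t\le t'\le T$,
\[
\EE\big(\hgt(Z_{t'})^\sigma\mid\cf_t\big)\ll\lambda^{C\ve T}\big(\lambda^{-c(t'-t)}\hgt(Z_t)^\sigma+1\big).
\]
\item If $\hgt(Z_0)\le\lambda^{\ve_0T}$ and $1\le R\le\lambda^{\ve_0T}$, then
\[
\PP(\alpha(Z_T)\ge R)\asymp\PP(\alpha^*(Z_T)\ge R)\asymp R^{-3}.
\]
\end{enumerate}
\end{thm}

\subsection{Proof of Theorem \ref{t:walk} (1)}
We use the height function method of Eskin, Margulis and Mozes \cite{EMM}. Let $J$ and $b$ be positive integers, $k:=6Jb$ and $\sigma:=6/k$. Call a block $[t,t+k)$ \emph{good} if each of its first $J$ consecutive subintervals of length $b$ contains a $1$-active time and a $2$-active time. For such a block let $x=x_{t,k}$ and $g=a^ku(x)$, and let $g^*$ be the inverse transpose of $g$. We claim that, for a suitable $J$ and all large $b$,
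\begin{equation}\label{eq:contract}
\EE|gw|^{-\sigma}\le\tfrac18|w|^{-\sigma}\quad\text{and}\quad\EE|g^*w|^{-\sigma}\le\tfrac18|w|^{-\sigma}\qquad(w\ne0).
\end{equation}

Let $|w|=1$. The first two coordinates of $gw$ are $\lambda^{k/3}(w_i+x_iw_3)$, and the third coordinate of $g^*w$ is $\lambda^{2k/3}(w_3-x_1w_1-x_2w_2)$. So each of $|gw|$ and $|g^*w|$ is at least $\lambda^{k/3}|\psi(x)|$ for some $\psi(x)=d_0+d_1x_1+d_2x_2$ with $\max_i|d_i|=1$.

If $|d_2|<1/(32n^3)$ and $|d_1|<1/(16n)$, then $|\psi(x)|\ge1/2$. Otherwise, take $i=2$ if $|d_2|\ge1/(32n^3)$, and $i=1$ if not. At an $i$-active time $t+j$, the coefficient of $\zeta_{t+j,i}$ in $\psi(x)$ has absolute value between $|d_i|\lambda^{-j}/(2n)$ and $2n|d_i|\lambda^{-j}$. Successive coefficients therefore decrease by a factor at least $3$. Choose $J$ of these bits with $j<k/6$ and fix all other bits. The $2^J$ resulting values of $\psi(x)$ are separated by $\gg\lambda^{-k/6}$.

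Hence each of the two norms is $\gg\lambda^{k/6}$ with probability at least $1-2^{-J}$, and it is always $\gg\lambda^{-k}$. For large $k$, the expectations in \eqref{eq:contract} are thus at most $2(\lambda^{-1}+2^{-J}\lambda^6)$. Taking $2^J\ge\lambda^7$ proves the claim.

Let $w$ be a shortest vector of $z\in X$. If $gw$ is not a shortest vector of $gz$, then $z$ contains a vector $w'$ independent of $w$ with $|w'|\ll_k|w|$. Since $w\times w'\in z^*$, this gives $\alpha(z)^2\ll_k\alpha^*(z)$. So in all cases
\[
\alpha(gz)^\sigma\le|gw|^{-\sigma}+O_k\big(\alpha^*(z)^{\sigma/2}\big),
\]
and the dual inequality also holds. By \eqref{eq:contract}, the function $\Phi:=\alpha^\sigma+(\alpha^*)^\sigma$ satisfies $\EE\,\Phi(gz)\le\frac14\Phi(z)+O_k(1)$ on a good block. On any block, $\Phi(gz)\le2\lambda^6\Phi(z)$.

Among $N\ge\ve T$ consecutive blocks, the proportion that are not good is at most $2J((1-\varrho)^b+\ve)$. Take $b$ large and $\ve_0$ small. Then the product of the factors $\frac14$ and $2\lambda^6$ over these blocks is at most $2^{-N}$. For arbitrary $N$ it is therefore at most $(4\lambda^6)^{\ve T}2^{-N}$. Iterating over the blocks from $t$ to $t'$, and absorbing an incomplete last block in the constant, proves (1).\qed

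\subsection{Entropy does not decrease}
We first show that entropy, averaged over neighbouring scales, is almost convex as a function of the shape of the boxes. Averaging over scales is familiar from \cite{HS}. The passage from submodularity to convexity is the one used for $L$-convex functions \cite{Murota}. Lemma \ref{l:three} below plays the role of the subcritical multislicing estimate of \cite{BH}.

All random variables in this section take finitely many values.

\begin{lem}\label{l:convex}
Let $V$ be a random vector in $\R^8$, let $\cg$ be a random variable, and let $k\ge1$. For $w\in\Z^8$, put
\[
F_0(w):=H\big((\lfloor\lambda^{w_i}V_i\rfloor)_{i\le8}\mid\cg\big),\qquad F(w):=\frac1{k^2}\sum_{j=0}^{k^2-1}F_0(w+j\one),
\]
where $\one=(1,\dots,1)$. If $w^{(1)}+w^{(2)}+w^{(3)}=0$ and all $|w^{(j)}|\le k$, then $\sum_jF(w^{(j)})\ge3F(0)-O(1)$.
\end{lem}

\begin{proof}
The $\lambda$-adic partitions of $\R$ are nested. Hence $F_0$, and so $F$, is submodular: $F(w\vee w')+F(w\wedge w')\le F(w)+F(w')$. Also, $F_0$ changes by at most $1$ when one coordinate changes by $1$. Put $\Gamma:=F(\one)-F(0)$. Then
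\begin{equation}\label{eq:linear}
F(w+\one)-F(w)=\frac{F_0(w+k^2\one)-F_0(w)}{k^2}=\Gamma+O(1/k)\qquad(|w|\le2k).
\end{equation}
Let $\one_A$ be the indicator vector of $A\subset\{1,\dots,8\}$, and set $y_i:=F(\one_{\{1,\dots,i\}})-F(\one_{\{1,\dots,i-1\}})$. Then $y\cdot\one=\Gamma$, and submodularity gives $F(\one_A)-F(0)\ge y\cdot\one_A$ for all $A$.

Suppose that $w\in[0,2k]^8$ vanishes outside $A$. The maximum and minimum of $w+\one_A$ and $\one$ are $w+\one$ and $\one_A$. So submodularity and \eqref{eq:linear} give
\[
F(w+\one_A)-F(w)\ge y\cdot\one_A-O(1/k).
\]
Any integer vector $w'\in[0,2k]^8$ is reached from $0$ by adding in turn the indicators of $\{w'\ge2k\},\dots,\{w'\ge1\}$. Hence $F(w')-F(0)\ge y\cdot w'-O(1)$. Take $w'=w^{(j)}+k\one$ and use \eqref{eq:linear} to get $F(w^{(j)})-F(0)\ge y\cdot w^{(j)}-O(1)$. Now sum over $j$.
\end{proof}

With $k$ understood, write $\overline H_\ell:=k^{-2}\sum_{j=0}^{k^2-1}H_{\ell+j}$.

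\begin{lem}\label{l:three}
Let $b,k\ge1$, and let $x^{(1)},x^{(2)},x^{(3)}\in\R^2$ have norm at most $4n$ and span a triangle of area at least $\lambda^{-2b}/(2n^2)$. Put $g_j:=a^ku(x^{(j)})$. If $\ell$ is large in terms of $k$, and $Z$ is a random lattice with $\hgt(Z)\le\lambda^{\ell/10}$, then
\[
\sum_{j=1}^3\overline H_\ell(g_jZ\mid\cg)\ge3\overline H_\ell(Z\mid\cg)-O(b).
\]
The implied constant does not depend on $k$.
\end{lem}

\begin{proof}
Let $U:=\cp_{\lfloor\ell/2\rfloor}(Z)$, with centre $z_U$. Write $Z=\exp(V)z_U$, where $V\in\mathfrak{sl}_3$ and $|V|\ll\lambda^{-\ell/2}$. We identify $\mathfrak{sl}_3$ with $\R^8$ by a basis of root vectors and diagonal matrices.

Let $g\in\{1,g_1,g_2,g_3\}$ and $\ell'\ge\ell$. Then $gZ=\exp(\Ad(g)V)gz_U$, and the injectivity radius at $gz_U$ is $\gg_k\lambda^{-\ell/5}$. For large $\ell$, the exponential chart at $gz_U$ is therefore uniformly bi-Lipschitz on a ball containing all values of $\Ad(g)V$. Also, $\cp_{\ell'}(gZ)$ determines $U$ up to $O(1)$ possibilities. It follows that
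\begin{equation}\label{eq:chart}
H_{\ell'}(gZ\mid\cg)=H(U\mid\cg)+H\big(\lfloor\lambda^{\ell'}\Ad(g)V\rfloor\mid U,\cg\big)+O(1).
\end{equation}

Let $g_0$ be the inverse of the matrix with columns $\xi_j:=(-x^{(j)},1)$, so that $\|g_0^{\pm1}\|\ll\lambda^{2b}$. Let $a_j$ be the diagonal matrix with $j$th entry $\lambda^{-2k/3}$ and other entries $\lambda^{k/3}$. For $w\in\R^3$,
\begin{align*}
|g_jw|&\asymp\max\{\lambda^{k/3}\dist(w,\R\xi_j),\ \lambda^{-2k/3}|w|\},\\
|a_jg_0w|&\asymp\max\{\lambda^{k/3}\dist(g_0w,\R g_0\xi_j),\ \lambda^{-2k/3}|g_0w|\}.
\end{align*}
Hence $g_j(a_jg_0)^{-1}$ and its inverse have norm $\lambda^{O(b)}$. At a cost $O(b)$, we may thus replace $g_j$ by $a_jg_0$, and $1$ by $g_0$, on the right of \eqref{eq:chart}.

The map $\Ad(a_j)$ is diagonal, with entries $\lambda^{w^{(j)}_i}$ for some $w^{(j)}\in\{0,\pm k\}^8$. Since $a_1a_2a_3=1$, we have $\sum_jw^{(j)}=0$. Apply Lemma \ref{l:convex} to $\lambda^\ell\Ad(g_0)V$, conditioned on $(U,\cg)$.
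\end{proof}

To obtain exponential estimates, we work conditionally on events that are not too rare. Suppose that the environment is $\ve$-regular on $[0,T)$. We call $E\in\cf_T$ \emph{$\ve$-admissible} if
\[
\PP(E)\ge\lambda^{-\ve T}\quad\text{and}\quad\max_{t\le T}\hgt(Z_t)\le\lambda^{\sqrt\ve\,T}\text{ on }E.
\]
Under $\PP_E:=\PP(\cdot\mid E)$, the entropy of $\zeta_{[0,T)}$ is at least $2T\log2-\ve T$. By the chain rule, the non-negative \emph{deficits}
\begin{equation}\label{eq:deficit}
2(t'-t)\log2-H(\zeta_{[t,t')}\mid\zeta_{[0,t)})
\end{equation}
of disjoint intervals $[t,t')\subset[0,T)$ have sum at most $\ve T$.

\begin{lem}\label{l:mono}
Let $\gamma>0$. If $\ve$ is small enough, $T$ is large enough and $E$ is $\ve$-admissible, then under $\PP_E$,
\[
H_\ell(Z_{t'}\mid\zeta_{[t,t')})\ge H_\ell(Z_t)-\gamma T\qquad\text{for all }0\le t\le t'\le T\text{ and }\ell\ge\gamma T.
\]
\end{lem}

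\begin{proof}
Fix $b\le k$, and cut $[t,t')$ into blocks of length $k$ and a shorter remainder. For a block $[t_1,t_1+k)$, let $\zeta$ be its bits, let $\cg:=\zeta_{[t,t_1)}$, and consider the increment
\[
\Delta:=\overline H_\ell(Z_{t_1+k}\mid\cg,\zeta)-\overline H_\ell(Z_{t_1}\mid\cg).
\]
The sum of the increments is $H_\ell(Z_{t'}\mid\zeta_{[t,t')})-H_\ell(Z_t)+O(k^2)$. With $A=\cp_{\ell+j}(Z_{t_1})$ and $B=\cp_{\ell+j}(Z_{t_1+k})$, the increment $\Delta$ is the average over $j<k^2$ of
\[
H(B\mid A,\cg,\zeta)-H(A\mid B,\cg,\zeta)+H(\zeta\mid A,\cg)-H(\zeta\mid\cg).
\]
In each term, the variable has at most $\lambda^{O(k)}$ possible values given the conditioning. So $\Delta=O(k)$. Moreover, by Lemma \ref{l:cont}, $\Delta$ is uniformly continuous in the law of $\zeta_{[0,t_1+k)}$, with a modulus depending only on $k$.

Suppose that the block has deficit at most $\sqrt\ve$, and that its first $b$ times include a $1$-active time and a $2$-active time. Replace $\zeta$ by fair bits independent of $\zeta_{[0,t_1)}$. By Pinsker's inequality this changes the law by $O(\ve^{1/4})$. So it changes $\Delta$ by at most $1$ if $\ve$ is small in terms of $k$.

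The new law is invariant under flipping the first $1$-active bit of the block, and under flipping the first $2$-active bit. The point $x_{t_1,k}$ and its two flips span a triangle of area at least $\lambda^{-2b}/(2n^2)$. Since $\sqrt\ve\,T\le\ell/10$ for small $\ve$, we can average Lemma \ref{l:three} over $\zeta$. This gives $\Delta\ge-O(b)$.

The number of other blocks is $O\big(\sqrt\ve\,T+(1-\varrho)^bT/k\big)$, by regularity and the bound on the deficits. The total loss is therefore
\[
O\big(bT/k+(1-\varrho)^bT+k\sqrt\ve\,T+k^2\big).
\]
Choose $b$, then $k$, then $\ve$, and then $T$.
\end{proof}

\subsection{The walk acquires almost full dimension}
We first treat a sum of many independent copies of $x_{t,2L}$. Such a sum is spread out enough to be compared with Lebesgue measure. Put $c_*:=c_0/(l_0+8)$.

\begin{lem}\label{l:sum}
For every $\eta>0$ there exist $r\in\N$ and $\ve'>0$ such that the following holds for large $L$. Let the environment be $\ve'$-regular on $[t,t+2L)$, and let $\Sigma$ be a sum of $r$ independent copies of $x_{t,2L}$. If $\hgt(y)\le\lambda^{c_*L}$ and $0\le\ell\le c_*L$, then
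\[
\PP\big(a^Lu(-\Sigma)y\in U\big)\ll_r\lambda^{\eta L-8\ell}\qquad\text{for all }U\in\cp_\ell.
\]
\end{lem}

\begin{proof}
We first show that every square of side $\lambda^{-2L}$ contains $\Sigma$ with probability at most $\lambda^{(\eta-4)L}$. The coordinate $\Sigma_1$ depends only on the bits of type $1$. So it suffices to prove, for $i=1,2$ and with the bits of the other type fixed, that $\Sigma_i$ lies in a given interval of length $\lambda^{-2L}$ with probability at most $\lambda^{(\eta/2-2)L}$.

Cut $[t,t+2L)$ into blocks of length $b$, and choose an $i$-active time in each block that has one. Call these times $t+j_1<t+j_2<\cdots$, and fix the bits at all other times. Up to an additive constant,
\[
\Sigma_i=\sum_q B_qd_q\lambda^{-j_q},
\]
where $1/n\le|d_q|\le n$ and the $B_q$ are independent binomial $(r,1/2)$ variables. Put $L_q:=\lfloor\lambda^{j_q-j_{q-1}}/(4n^2)\rfloor$ if the two times lie in adjacent blocks, and $L_q:=1$ otherwise. Then $L_q\le\lambda^{2b}$. If $\ve'\le1/(2b)$, regularity gives
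\[
\sum_q\log(L_q/2)\ge2L-O\big(L/b+((1-\varrho)^b+\ve')L+b\big).
\]
For $b$ large, $\ve'$ small and $L$ large, this is at least $(2-\eta/4)L$.

Cut $\Z$ into intervals of $L_q$ integers, and confine each $B_q$ to one of its intervals. Since $(L_q-1)n\lambda^{-j_q}\le\lambda^{-j_{q-1}}/(4n)$, distinct tuples $(B_q)$ then give values of $\Sigma_i$ at least $\lambda^{-2L}/(2n)$ apart. Hence the probability in question is
\[
\ll\prod_q\sum_{\text{intervals }\mathcal I}\ \max_{l\in\mathcal I}\PP(B_q=l)\le\prod_q\Big(\frac1{L_q}+2\max_l\PP(B_q=l)\Big)\le\prod_q\frac2{L_q}.
\]
The middle inequality uses the unimodality of the binomial law, and the last holds if $r$ is large in terms of $b$. This proves the bound for squares.

Moving $x$ within a square of side $\lambda^{-2L}$ moves $a^Lu(x)y$ by $O(\lambda^{-L})$. So there is a ball $U'$ of radius $O(\lambda^{-\ell})$ such that the probability in the lemma is at most $\lambda^{\eta L}$ times the Lebesgue measure of
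\[
\{x:|x|\le4nr+1,\ a^Lu(x)y\in U'\}.
\]
Choose a smooth $f\ge1_{U'}$ with $\int f\,d\mu_X\ll\lambda^{-8\ell}$ and $\|f\|\ll\lambda^{l_0\ell}$. By Theorem \ref{t:KM} (3), this measure is $\ll_r\lambda^{-8\ell}+\lambda^{l_0\ell-c_0L}\ll\lambda^{-8\ell}$.
\end{proof}

Entropy is bounded and does not decrease, so it is almost constant over some stretch of time. At the end of that stretch, the position carries almost no information about the recent bits. This allows us to resample them many times, which produces the sum $\Sigma$. The mechanism is a quantitative relative of Ledrappier's invariance principle \cite{Ledrappier}.

\begin{prop}\label{p:high}
For every $\eta\in(0,1)$ there exists $\vartheta\in(0,1)$ with the following property. If $\ve$ is small enough, $T$ is large enough and $E$ is $\ve$-admissible, then under $\PP_E$,
\[
H_\ell(Z_T)\ge(8-\eta)\ell,\qquad\text{where }\ell:=\lfloor\vartheta T\rfloor.
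\]
\end{prop}

\begin{proof}
Let $r$ be given by Lemma \ref{l:sum} for $\eta':=c_*\eta/10$. Put
\[
\delta:=\eta'/(3r),\qquad L:=\lfloor\delta T/1000\rfloor,\qquad\vartheta:=c_*\delta/1500.
\]
Then $c_*L/2\le\ell\le c_*L$ for large $T$. Choose $\gamma>0$ so that $\gamma T\le\min\{\delta L/2,\ell\}$ for large $T$. Take $\ve$ so small that Lemma \ref{l:mono} holds for this $\gamma$, that Lemma \ref{l:sum} applies to all subintervals of length $2L$, and that $\ve T\le\delta L$ and $\sqrt\ve\,T\le c_*L/2$.

\smallskip
\noindent\textbf{Step 1: a window whose bits are forgotten.}
For a window $[t,t+2L)$, let $\zeta$ be its bits and let $Y:=\cp_{10L}(Z_{t+2L})$. By Lemma \ref{l:mono}, their mutual information satisfies
\[
H(Y)-H(Y\mid\zeta)\le H_{10L}(Z_{t+2L})-H_{10L}(Z_t)+\gamma T.
\]
Sum this over the $\lfloor T/(2L)\rfloor\ge499/\delta$ consecutive windows in $[0,T)$. The differences telescope to at most $80L+O(1)$, by \eqref{eq:maxent}. So some window has mutual information at most $\delta L$. Fix this window. Its deficit \eqref{eq:deficit} is at most $\delta L$, and therefore
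\begin{equation}\label{eq:forgot}
H(\zeta\mid\zeta_{[0,t)})\ge4L\log2-\delta L,\qquad H(\zeta\mid Y)\ge4L\log2-2\delta L.
\end{equation}

\smallskip
\noindent\textbf{Step 2: resampling.}
We define a Markov chain $\xi_0',\xi_1,\xi_1',\dots,\xi_r,\xi_r'$ of bit strings in $E$. Draw $\xi_0'$ from $\PP_E$. Draw $\xi_j$ from $\PP_E$ conditioned to have the same value of $Y$ as $\xi_{j-1}'$. Draw $\xi_j'$ from $\PP_E$ conditioned to have the same bits before time $t$ as $\xi_j$. Every term of the chain has law $\PP_E$.

Write $x:=x_{t,2L}$ and $z_j:=Z_t(\xi_j')$, and note that $z_j=Z_t(\xi_j)$ for $j\ge1$. The points $a^{2L}u(x(\xi_j))z_j$ and $a^{2L}u(x(\xi'_{j-1}))z_{j-1}$ lie in the same cell of $\cp_{10L}$. Hence
\[
\dist\big(z_j,\ u(x(\xi_{j-1}')-x(\xi_j))z_{j-1}\big)\ll\lambda^{-8L}.
\]
Combining these $r$ relations gives
\begin{equation}\label{eq:resample}
\dist\big(Z_{t+L}(\xi_r'),\ a^Lu(-\Sigma)y\big)\ll_r\lambda^{-7L},
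\end{equation}
where
\[
\Sigma:=\sum_{j=1}^rx(\xi_j),\qquad y:=u\Big(x_{t,L}(\xi_r')+\sum_{j=0}^{r-1}x(\xi_j')\Big)z_0.
\]
The lattice $y$ is determined by $\cg:=(\xi_0',\zeta(\xi_1'),\dots,\zeta(\xi_r'))$, and $\hgt(y)\le\lambda^{c_*L}$ for large $T$.

\smallskip
\noindent\textbf{Step 3: the entropy estimate.}
By \eqref{eq:forgot} and the chain rule, the $2r$ variables $\zeta(\xi_j),\zeta(\xi_j')$, $1\le j\le r$, have joint entropy at least $8rL\log2-3r\delta L$ given $\xi_0'$. Hence
\[
H\big(\zeta(\xi_1),\dots,\zeta(\xi_r)\mid\cg\big)\ge4rL\log2-\eta'L.
\]
In other words, the conditional law of these bits given $\cg$ has mean relative entropy at most $\eta'L$ with respect to the uniform law. By the data processing inequality, the same bound holds for the two induced laws of $\cp_\ell(a^Lu(-\Sigma)y)$. Under the uniform law, Lemma \ref{l:sum} bounds the probability of each cell by $O_r(\lambda^{\eta'L-8\ell})$. Therefore
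\[
H_\ell\big(a^Lu(-\Sigma)y\mid\cg\big)\ge8\ell-2\eta'L-O_r(1).
\]
By \eqref{eq:resample}, and since $\xi'_r$ has law $\PP_E$, the same lower bound holds for $H_\ell(Z_{t+L})$. Finally, Lemma \ref{l:mono} from time $t+L$ to time $T$ gives
\[
H_\ell(Z_T)\ge8\ell-3\eta'L-O_r(1)\ge(8-\eta)\ell.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:walk} (2)}
We show that, if $\ve_0$ is small, there is $c'>0$ such that
\begin{equation}\label{eq:equi}
\EE f(Z_T)=\int f\,d\mu_X+O(\lambda^{-c'T}\|f\|).
\end{equation}
We may assume that $\int f\,d\mu_X=0$. Let $\eta\in(0,1)$ be chosen below, and let $\vartheta$ be as in Proposition \ref{p:high}. Put $T':=\lfloor T/(1+\vartheta/4)\rfloor$, $\ell:=\lfloor\vartheta T'\rfloor$ and $J:=T-T'=\ell/4+O(1)$. With $\ve_1:=2\ve_0$, the environment is $\ve_1$-regular on $[0,T')$ and $\hgt(Z_0)\le\lambda^{\ve_1T'}$.

By part (1) and Markov's inequality, if $\ve_0$ is small then $\max_{t\le T'}\hgt(Z_t)\le\lambda^{\sqrt{\ve_1}\,T'}$ outside an event of probability at most $\lambda^{-\ve_1T'}$. Call $U\in\cp_\ell$ \emph{heavy} if $\PP(Z_{T'}\in U)>\lambda^{-(8-2\eta)\ell}$. Let $E$ be the event that the height bound holds and $Z_{T'}$ lies in a heavy cell. There are at most $\lambda^{(8-2\eta)\ell}$ heavy cells. So by Proposition \ref{p:high}, $E$ is not $\ve_1$-admissible, which means that $\PP(E)<\lambda^{-\ve_1T'}$. Thus, outside an event of probability at most $2\lambda^{-\ve_1T'}$, the point $Z_{T'}$ lies in a cell $U$ with $\PP(Z_{T'}\in U)\ll\lambda^{2\eta\ell}\mu_X(U)$.

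The function $\tilde f(z):=\EE f(a^Ju(x_{T',J})z)$ has Lipschitz constant $O(\lambda^J\|f\|)$. Summing over cells, we get
\begin{equation}\label{eq:end}
\EE f(Z_T)=\EE\tilde f(Z_{T'})\ll\lambda^{2\eta\ell}\|\tilde f\|_{L^2}+(\lambda^{J-\ell}+\lambda^{-\ve_1T'})\|f\|.
\end{equation}
Let $x,x'$ be independent copies of $x_{T',J}$. By Theorem \ref{t:KM} (2),
\[
\|\tilde f\|_{L^2}^2=\EE\int f\big(u(\lambda^J(x-x'))z\big)f(z)\,d\mu_X(z)\ll\|f\|^2\,\EE(1+\lambda^J|x-x'|)^{-c_0}.
\]
We have $|x-x'|\gg\lambda^{-J/2}$ unless the two copies agree in all $1$-active bits in $[T',T'+J/2)$. For small $\ve_0$, regularity with $b=1$ gives at least $\varrho J/5$ such bits. Hence $\|\tilde f\|_{L^2}\ll\lambda^{-c''\ell}\|f\|$, where $c''\in(0,1)$ does not depend on $\eta$. Taking $\eta=c''/4$ in \eqref{eq:end} proves \eqref{eq:equi}.

Convolve the indicators of $\{\alpha\ge2R\}$ and $\{\alpha\ge R/2\}$ with a fixed smooth probability density supported near the identity. This gives $f_-\le1_{\{\alpha\ge R\}}\le f_+$ with $\|f_\pm\|\ll1$, and $\int f_\pm\,d\mu_X\asymp R^{-3}$ by Theorem \ref{t:KM} (1). Decreasing $\ve_0$ only strengthens the hypotheses, so we may assume that $3\ve_0<c'$. Then \eqref{eq:equi} gives the estimate for $\alpha$. The proof for $\alpha^*$ is identical.\qed

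\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Reference measures and their random walks}
Grouping the digits in pairs replaces $(m,n)$ by $(m^2,n^2)$ and changes none of $K$, $\theta$ and $P$. If $i\ne i'$ are columns with $N_i\ge2$, then the new columns $(i,i')$ and $(i',i)$ have equally many digits, and $(i,i)$ has at least two. So we may assume that $D$ contains four distinct digits $e_1,e_1',e_2,e_2'$ such that
\begin{itemize}
\item $e_1$ and $e_1'$ lie in different columns with equally many digits;
\item $e_2$ and $e_2'$ lie in the same column.
\end{itemize}
Fix an integer $M\ge1/\theta$ with $\lambda:=m^M\ge100n^2$, and put $\varrho:=1/(mn^2)$.

Let $N(e)$ be the number of digits in the column of $e$. For $\beta\in[0,1]$, consider the probability vector $p_\beta(e):=N(e)^{\beta-1}m^{-P(\beta)}\ge\varrho$ on $D$. A \emph{reference measure} is a product $\nu=\bigotimes_{j\ge1}p_{\beta_j}$ with all $\beta_j\in[0,1]$. Under $\nu$, the variables $\varphi_j:=\log_mN(\omega_j)$ are bounded and independent, with means $P'(\beta_j)$. We have
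\begin{equation}\label{eq:square}
-\log_m\nu(Q_k(\omega))=\sum_{j\le k}\big(P(\beta_j)-\beta_j\varphi_j\big)+\sum_{j\le\theta k}\varphi_j.
\end{equation}
Put $h(\beta):=P(\beta)-\beta P'(\beta)$, so that $S=h+\theta P'$. The mean of \eqref{eq:square} is
\begin{equation}\label{eq:mean}
\mathcal E(k):=\sum_{j\le k}h(\beta_j)+\sum_{j\le\theta k}P'(\beta_j).
\end{equation}
If the fibres are uniform, there is only one reference measure, and \eqref{eq:square} equals $k\hdim K+O(1)$.

We now disintegrate $\nu$ into infinite convolutions, in the manner of \cite{GSSY}. For $t\ge0$, put $j_1(t):=Mt+1$ and $j_2(t):=\lfloor\theta Mt\rfloor+1$. Both are strictly increasing in $t$. Let $\bar\omega$ be obtained from $\omega$ by replacing $e_i'$ with $e_i$ at every position $j_i(t)$, for $i=1,2$. Define
\[
v_{t,i}:=\begin{cases}\lambda^t\diag(m,n)^{-j_i(t)}(e_i'-e_i)&\text{if }\bar\omega_{j_i(t)}=e_i,\\0&\text{otherwise}.\end{cases}
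\]
Since $\lambda^t=m^{Mt}=n^{\theta Mt}$, this is an environment in the sense of Definition \ref{d:env}. At an $i$-active time, let $\zeta_{t,i}$ be the indicator of $\omega_{j_i(t)}=e_i'$. At other times, let $\zeta_{t,i}$ be an auxiliary fair bit.

The four digits are distinct and $p_\beta(e_i)=p_\beta(e_i')$. So, given $\bar\omega$, the bits are independent and fair. From now on $\PP$ denotes this conditional law. We have $\pi(\omega)=\pi(\bar\omega)+\sum_{t,i}\lambda^{-t}\zeta_{t,i}v_{t,i}$. Starting the walk at $Z_0:=u(\pi(\bar\omega))\Z^3$, which has bounded height, we obtain
\begin{equation}\label{eq:orbit}
a^Tu(\pi(\omega))\Z^3=u(O(1))Z_T.
\end{equation}
Note also that the $\varphi_j$, and hence $\nu(Q_k(\omega))$, depend only on $\bar\omega$.

For fixed $i$, the events that $t$ is $i$-active are independent, with probability at least $\varrho$. There are at most $T^4$ families of intervals in Definition \ref{d:env}. So Hoeffding's inequality gives
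\begin{equation}\label{eq:irregular}
\nu\big(\text{the environment is not $\ve$-regular on }[0,T)\big)\le2T^4e^{-2\ve^3T}.
\end{equation}

Next we recall Dani's correspondence. In case (1) of Theorem \ref{t:main}, define for $A>0$
\[
E_T(A):=\big\{\omega:\alpha(a^Tu(\pi(\omega))\Z^3)>A\lambda^{\kappa T/3}\big\}.
\]
The vectors of $a^Tu(x)\Z^3$ are $(\lambda^{T/3}(qx-p),\lambda^{-2T/3}q)$. Put $q_T:=\lambda^{T/(1+\tau)}$. Such a vector has norm less than $\lambda^{-\kappa T/3}$ exactly when $|q|<q_T$ and $|qx-p|<q_T^{-\tau}$. It follows that
\begin{equation}\label{eq:dani}
\limsup_{T\to\infty}E_T(1)\subset\pi^{-1}(W(\tau))\subset\limsup_{T\to\infty}E_T(1/\lambda).
\end{equation}
For the first inclusion, note that if one pair $(p,q)$ serves for infinitely many $T$, then $qx=p$ and all its multiples are solutions. For the second, choose $T$ with $q_{T-1}\le q<q_T$.

The vectors of the dual lattice are $(\lambda^{-T/3}q,\lambda^{2T/3}(p-q\cdot x))$. So in case (2), \eqref{eq:dani} holds with $\alpha^*$ and $W^*$ in place of $\alpha$ and $W$. The rest of the proof uses only \eqref{eq:dani} and Theorem \ref{t:walk}, and we write it for case (1). Throughout, $s:=s(\kappa)$ and $\kappa$ is small in terms of $K$.

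\subsection{The upper bound}
By \eqref{eq:orbit}, Theorem \ref{t:walk} (2), and \eqref{eq:irregular} with $\ve=\ve_0$, we have $\nu(E_T(A))\ll_A\lambda^{-\kappa T}$, uniformly over all reference measures. On a square of level at least $MT$, the point $\pi(\omega)$ varies by $O(\lambda^{-T})$. So if such a square meets $E_T(1/\lambda)$, it is contained in $E_T(A)$ for a fixed $A>0$. Therefore
\begin{equation}\label{eq:mass}
\sum_{\substack{Q\text{ of level }k\\Q\cap E_T(1/\lambda)\ne\emptyset}}\nu(Q)\ll m^{-\kappa MT}\qquad(k\ge MT).
\end{equation}
If the fibres are uniform, \eqref{eq:mass} shows that $E_T(1/\lambda)$ is covered by $O(m^{sMT})$ squares of level $MT$. The upper bound then follows from \eqref{eq:dani}.

Suppose now that the fibres are not uniform. Given $T$, put $k_i:=\theta^{-i}MT$ for $i\in\Z$. Let $\nu_T$ be the reference measure with $\beta_j=\beta_+$ for $j\le k_{-1}$ and $\beta_j=\beta_-$ for $j>k_{-1}$.

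\begin{lem}\label{l:scale}
For every $\eta>0$ there exists $L$ such that, for every $T$ and every $\omega$, some $i$ with $|i|\le L$ satisfies
\[
-\log_m\nu_T(Q_{k_i}(\omega))\le(s+\eta)k_i+\kappa k_0\,1_{\{i\ge0\}}+O(1).
\]
\end{lem}

\begin{proof}
For $i<0$, \eqref{eq:mean} gives $\mathcal E(k_i)=sk_i+O(1)$. For $i\ge0$, using $h+P'=S+(1-\theta)P'$ and \eqref{eq:beta}, it gives
\[
\mathcal E(k_i)=sk_i+k_{-1}(1-\theta)\big(P'(\beta_+)-P'(\beta_-)\big)+O(1)=sk_i+\kappa k_0+O(1).
\]
Put $y_i:=\sum_{j\le k_i}(\varphi_j-P'(\beta_j))$, so that $y_i=O(k_i)$. By \eqref{eq:square}, the left side of the inequality in the lemma is $\mathcal E(k_i)+Y_i$, where
\[
Y_i:=\begin{cases}y_{i-1}-\beta_+y_i&\text{if }i<0,\\y_{i-1}-\beta_-y_i-(\beta_+-\beta_-)y_{-1}&\text{if }i\ge0.\end{cases}
\]
Suppose that $Y_i>\eta k_i$ for all $|i|\le L$. Iterating the inequalities with $i<0$ gives
\[
y_{-1}<\beta_+^{-L}y_{-L-1}-\eta k_{-1}=\big(O((\theta/\beta_+)^L)-\eta\big)k_{-1}.
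\]
This is negative for large $L$, because $\beta_+>\theta$.

Now put $y_i':=y_i-\frac{\beta_+-\beta_-}{1-\beta_-}y_{-1}$. Then $Y_i=y_{i-1}'-\beta_-y_i'$ for $i\ge0$, and iteration gives
\[
y_{-1}'>\eta k_0+\beta_-^{L+1}y_L'=\big(\eta+O((\beta_-/\theta)^L)\big)k_0.
\]
This is positive for large $L$, because $\beta_-<\theta$. But $y_{-1}'=\frac{1-\beta_+}{1-\beta_-}y_{-1}$ has the same sign as $y_{-1}$, a contradiction.
\end{proof}

Cover each $\omega\in E_T(1/\lambda)$ by the square given by Lemma \ref{l:scale}. For each $i$, this uses $O(m^{(s+\eta)k_i})$ squares of level $k_i$. For $i<0$ this holds because $\nu_T$ has total mass $1$, and for $i\ge0$ it follows from \eqref{eq:mass}. The sum of the $(s+2\eta)$th powers of the diameters of their images is thus $O_L(m^{-\eta\theta^LMT})$, which is summable in $T$. By \eqref{eq:dani}, $\hdim(K\cap W(\tau))\le s+2\eta$. Since $\eta$ is arbitrary, the upper bound follows.

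\subsection{The lower bound}
We will condition a reference measure on a sparse sequence of the events $E_T(1)$. The next lemma controls how much this increases the mass at intermediate scales. Put $c_1:=\min\{c,\sigma\ve_0\}$, with the constants of Theorem \ref{t:walk}, and assume that
\begin{equation}\label{eq:small}
\kappa<\ve_0\quad\text{and}\quad2\kappa\le c_1(1-\theta).
\end{equation}

\begin{lem}\label{l:local}
Let $T$ be large, and suppose that the environment of $\bar\omega$ is $T^{-1/4}$-regular on $[0,T)$. Then there is an event $A_T\in\cf_T$, contained in $E_T(1)$, such that
\begin{align}
\PP(A_T\mid\cf_t)&\gg\lambda^{-\kappa T}&&\text{for }0\le t\le T^{2/3},\label{eq:low}\\
\PP(A_T\mid\cf_t)&\ll\lambda^{-\kappa T}+\lambda^{O(T^{3/4})-c_1(T-t)}&&\text{for }0\le t\le T.\label{eq:up}
\end{align}
\end{lem}

\begin{proof}
Let $R:=C_0\lambda^{\kappa T/3}$, where $C_0$ is a constant so large that $\alpha(Z_T)\ge R$ implies $\omega\in E_T(1)$; see \eqref{eq:orbit}. Put $t_0:=\lceil T/2\rceil$ and
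\[
A_T:=\{\alpha(Z_T)\ge R\}\cap\{\hgt(Z_{t'})\le TR\text{ for all }t_0\le t'\le T\}.
\]
By \eqref{eq:small}, $TR\le\lambda^{\ve_0T/3}$ for large $T$.

If $t\le T^{2/3}$, then $\hgt(Z_t)\le\lambda^{O(T^{2/3})}$. So Theorem \ref{t:walk} (2) applies on $[t,t')$ for every $t'\in[t_0,T]$. Given $\cf_t$, the first event in the definition of $A_T$ has probability $\asymp R^{-3}$, and the second fails with probability $\ll T(TR)^{-3}$. This proves \eqref{eq:low}.

For \eqref{eq:up}, let $t\ge t_0$. We may assume that $\hgt(Z_t)\le TR$, since otherwise the conditional probability is zero.

\smallskip
\noindent\textbf{Case 1:} $TR\le\lambda^{\ve_0(T-t)}$. Then $T-t\gg_\kappa T$, so the environment is $\ve_0$-regular on $[t,T)$. Theorem \ref{t:walk} (2) gives $\PP(A_T\mid\cf_t)\ll R^{-3}$. This case includes $t=t_0$, and by averaging the same bound holds for all $t<t_0$.

\smallskip
\noindent\textbf{Case 2:} $TR>\lambda^{\ve_0(T-t)}$. By Theorem \ref{t:walk} (1) and Markov's inequality,
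\[
\PP(A_T\mid\cf_t)\ll\lambda^{CT^{3/4}}\big(T^\sigma\lambda^{-c(T-t)}+R^{-\sigma}\big)\ll T\lambda^{CT^{3/4}-c_1(T-t)}.\qedhere
\]
\end{proof}

From now on, put $k_j:=\theta^{-2^j}$ and $T_j:=\lfloor k_j/M\rfloor$, and define
\[
\Lambda(k):=\frac\kappa{1-\theta}\,\mathrm{Leb}\Big([0,k]\cap\bigcup_{j\ge1}[\theta k_j,k_j]\Big).
\]
Thus $\Lambda$ grows by $\kappa k_j$ across $[\theta k_j,k_j]$ and is constant elsewhere. We show first that $\Lambda$ bounds the cost of the conditioning, and then that a suitable reference measure can pay this cost.

\begin{lem}\label{l:transfer}
For every reference measure $\nu$ there is a probability measure $\nu^*$, carried by $\limsup E_T(1)$, such that
\[
-\log_m\nu^*(Q_k(\omega))\ge\mathcal E(k)-\Lambda(k)-o(k)\qquad\text{for $\nu^*$-almost every }\omega.
\]
\end{lem}

\begin{proof}
By \eqref{eq:irregular} and the Borel--Cantelli lemma, for almost every $\bar\omega$ there is a least $j_0\ge2$ such that, for all $j\ge j_0$, Lemma \ref{l:local} applies to $T_j$ and $T_{j-1}\le T_j^{2/3}$. We define a new law $\PP^*$ for the bits. Those before time $T_{j_0-1}$ remain independent and fair. For $j\ge j_0$, given $\cf_{T_{j-1}}$, the bits in $[T_{j-1},T_j)$ are distributed according to $\PP$ conditioned on $A_{T_j}$. This is possible by \eqref{eq:low}.

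Let $\nu^*$ be the law of $\omega$ when $\bar\omega$ has the same law as under $\nu$ and the bits have law $\PP^*$. It is carried by $\limsup E_T(1)$.

For $t\le T_{j_0-1}$, the density of $\PP^*$ with respect to $\PP$ on $\cf_t$ is $1$. For $j\ge j_0$ and $T_{j-1}<t\le T_j$, it is
\[
\frac{\PP(A_{T_j}\mid\cf_t)}{\PP(A_{T_j}\mid\cf_{T_{j-1}})}\prod_{i=j_0}^{j-1}\frac{1_{A_{T_i}}}{\PP(A_{T_i}\mid\cf_{T_{i-1}})}.
\]
Put $k:=Mt$, so that $k_{j-1}<k\le k_j$. By Lemma \ref{l:local}, this density is at most
\[
m^{\kappa(k_1+\dots+k_{j-1})+O(j)}\big(1+m^{\kappa k_j-c_1(k_j-k)+o(k_j)}\big).
\]
By \eqref{eq:small}, the last factor is $O(1)$ if $k\le\theta k_j$, and it is at most $m^{\kappa(k-\theta k_j)/(1-\theta)+o(k)}$ if $k>\theta k_j$. So in all cases the density is at most $m^{\Lambda(k)+o(k)}$, uniformly in $\bar\omega$.

Given $\bar\omega$, the square $Q_k(\omega)$ is determined by $\cf_t$. Indeed, a later bit of type $1$ affects a position beyond $k$. A later bit of type $2$ affects a position beyond $\theta k$ and does not change its column. Integrating over $\bar\omega$, we obtain
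\[
\nu^*(Q)\le m^{\Lambda(k)+o(k)}\nu(Q)\qquad\text{for every square $Q$ of level }k\in M\N.
\]
By \eqref{eq:square} and the strong law of large numbers, $-\log_m\nu(Q_k(\omega))=\mathcal E(k)+o(k)$ for $\nu$-almost every $\omega$. This property depends only on $\bar\omega$, so it also holds $\nu^*$-almost everywhere. This proves the lemma for $k\in M\N$. The general case follows because the squares are nested.
\end{proof}

\begin{lem}\label{l:reference}
There is a reference measure with $\mathcal E(k)\ge sk+\Lambda(k)-o(k)$.
\end{lem}

\begin{proof}
If the fibres are uniform, then $\mathcal E(k)=(s+\kappa)k+O(1)$ and $\Lambda(k)\le\kappa k+o(k)$, which suffices.

Otherwise, put $b_0=b_1=\beta_+$. For each $i\ge1$, let $b_g$ increase linearly from $\beta_-$ to $\beta_+$ as $g$ runs from $2^i$ to $2^{i+1}-1$. Set $\beta_j:=b_g$ for $\theta^{1-g}<j\le\theta^{-g}$. By \eqref{eq:mean}, up to an error $O(\log k)$, the function $\mathcal E$ is continuous and piecewise linear. Its slope on $[\theta^{1-g},\theta^{-g}]$ is
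\[
h(b_g)+\theta P'(b_{g-1})=S(b_g)+\theta\big(P'(b_{g-1})-P'(b_g)\big).
\]
If $g=2^i$, the interval is $[\theta k_i,k_i]$, and $b_{g-1}=\beta_+$ and $b_g=\beta_-$. By \eqref{eq:beta}, the slope is then $s+\kappa/(1-\theta)$. For the other values of $g$, we have $S(b_g)\ge s$ and $b_g-b_{g-1}\to0$, so the slope is at least $s-o(1)$. Integrating gives the claim.
\end{proof}

Apply Lemma \ref{l:transfer} to the measure of Lemma \ref{l:reference}. By \eqref{eq:dani}, $\pi_*\nu^*$ is carried by $K\cap W(\tau)$. By Lemma \ref{l:mdp}, it vanishes on sets of dimension less than $s$. Hence $\hdim(K\cap W(\tau))\ge s$.

Finally, $s(\cdot)$ is strictly decreasing, so the upper bound gives $\hdim(K\cap W(\tau'))<s$ for every $\tau'>\tau$. Thus $\pi_*\nu^*$ is carried by the points of exact exponent $\tau$, and these also have dimension $s$. This completes the proof of Theorem \ref{t:main}.\qed

\end{document}
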